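\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}

\begin{document}

\title{Quantum Groups And Their Homogeneous Spaces\\As Groupoid C*-algebras}
\author{Claude}
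\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every compact semisimple Lie group $G$ and every $0<q<1$,
the C*-algebra $C(G_q)$ is isomorphic to its crystal limit, and hence to the
C*-algebra of an explicit groupoid independent of $q$. The same holds for all
quotients by closed Poisson--Lie subgroups, and the isomorphisms respect both
the left and the right action of the maximal torus.
\end{abstract}

\section{Introduction}

A groupoid model \cite{Re} allows one to read the structure of a C*-algebra
from a dynamical picture. For a compact quantum group the expected picture is
the decomposition of the group into symplectic leaves, which parametrize the
irreducible representations \cite{So}. Sheu \cite{Sh1} embedded $C(SU(n)_q)$
and $C(S_q^{2n+1})$ into C*-algebras of Toeplitz groupoids, and in \cite{Sh2}
he asked whether they are groupoid C*-algebras in their own right. He proved
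this for the spheres, with a groupoid independent of $q$, and announced it for
$SU(3)_q$.

Further examples have been settled since. Hong and Szyma\'nski \cite{HS}
described the spheres and projective spaces by graphs, and D'Andrea \cite{DA}
identified the path groupoid of their sphere with Sheu's groupoid. Giselsson
\cite{G2} showed that $C(SU(3)_q)$ is the algebra of a $2$-graph. For
$SO_q(4)/SO_q(2)$ see \cite{BDS}, and for graph models of flag manifolds, whose
algebras are AF, see \cite{DZ} and the references there.

For a general simply connected compact semisimple group $G$ there are two
separate results. Extending Nagy's work on $SU(3)$ \cite{Na}, Giselsson
\cite{G1} proved that the algebras $C(G_q)$ with $0<q<1$ are mutually
isomorphic, equivariantly for the right action of the maximal torus $T$. On the
other hand, Matassa and Yuncken \cite{MY} used crystal bases to construct a
limit $C(G_0)$ and showed that it is a higher-rank graph algebra (see also
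\cite{GP} for type $A$). Sims and Yuncken \cite{SY} then described its
groupoid directly in terms of crystals. Whether $C(G_q)$ is isomorphic to
$C(G_0)$ is left open in \cite{MY} and \cite{G2}. To our knowledge, $SU(2)$ and
$SU(3)$ are the only simply connected simple groups for which it was known.

In this paper we prove that $C(G_q/K_q)\simeq C(G_0/K_0)$ for every $G$, every
closed Poisson--Lie subgroup $K$ and every $0<q<1$. In fact the continuous
field of these algebras is trivial over $[0,1)$. This answers the question of
Matassa and Yuncken, and Sheu's question for all $SU(n)_q$. Our isomorphisms
are $T\times T$-equivariant, which strengthens \cite{G1} even between two
nonzero parameters. It follows that quotients by closed subgroups of
$T\times T$ are also groupoid C*-algebras, and that the multiparameter quantum
groups of \cite{LS} are twisted groupoid C*-algebras. The groupoids are
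explicit, while the isomorphisms are obtained as limits.

As in \cite{NT,G1}, we argue by induction on the dimension of the leaves. The
lifting lemma of \cite{Na} used in \cite{G1} gives no control over the left
action of $T$. We replace it by a direct construction, based on quasicentral
approximate units \cite{Ar} and on gradual interpolation in the manner of Berg
\cite{Be}. The estimates that make this possible are Lemmas \ref{change} and
\ref{repeat}.

\section{Quantum homogeneous spaces and Toeplitz operators}

Our conventions for $U_q\mathfrak{g}$ and for crystals are those of
\cite{Ka,MY}; in particular $\Delta F_i=F_i\otimes1+K_i\otimes F_i$ and
$q_i=q^{(\alpha_i,\alpha_i)/2}$. Let $G$ be simply connected, compact and
semisimple, with weight lattice $P=\hat T$, simple roots $\alpha_i$ and Weyl
group $W$. For dominant $\lambda$, let $B(\lambda)$ be the crystal of the simple
module $V_\lambda$, with operators $\tilde e_i,\tilde f_i$, string lengths
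$\varepsilon_i,\varphi_i$ and extremal elements $b_{w\lambda}$. We identify
$B(\lambda+\mu)$ with the highest component of $B(\lambda)\otimes B(\mu)$.

The global basis $\{\zeta_b\}$ specializes to a basis of $V_\lambda$ for each
$0<q<1$. Its Gram matrix $g(q)$ for the invariant inner product is polynomial in
$q$, with $g(0)=1$, and the extremal basis vectors have norm one. Let
$c_{b,b'}\in C(G_q)$ be the matrix coefficients in this basis. Put
$x_b=c_{b,b_\lambda}$, and abbreviate $x_{b_{w\lambda}}$ to $x_{w\lambda}$.

Fix a set $S$ of simple roots. Let $P^S$ be the lattice of weights orthogonal to
$S$, with dominant part $P_+^S$ and dual torus $T_S$, and let $\rho_S$ be the
sum of the fundamental weights in $P^S$. Let $W^S$ be the set of shortest
representatives of $W/W_S$. Let $Y$ be the quotient of $G$ by the connected
semisimple subgroup with simple roots $S$; thus $Y=G$ when $S=\emptyset$. By
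\cite[Corollary 2.4]{NT},
\[
C(Y_q)=C^*(\{x_b\mid b\in B(\lambda),\ \lambda\in P_+^S\}).
\]
The action of $T\times T$ by left and right translations corresponds to the
grading $\deg x_b=(\wt b,\lambda)$. In order to compare different values of $q$,
we let $\cP$ be the free unital $*$-algebra on these symbols $x_b$, with the
same grading.

Let $Z$ be the unilateral shift on $\ell^2(\ZZ_\geq)$, $N$ the number operator
and $p$ the projection onto $e_0$. Let $\cT=C^*(Z)$, with symbol map
$\sigma(Z)=z\in C(\TT)$. Put
\[
\sa_q=Z^*(1-q^{2N})^{1/2},\qquad \sg_q=q^N,
\]
so that $\sa_0=Z^*$ and $\sg_0=p$. The standard representation of $C(SU(2)_q)$
sends the fundamental matrix to
$\left(\begin{smallmatrix}\sa_q&-q\sg_q\\ \sg_q&\sa_q^*\end{smallmatrix}\right)$.
Composing it with restriction to the $i$-th copy of $SU(2)_{q_i}$ gives
$\pi_i^q:C(G_q)\to\cT$. The operator $\pi_i^q(c_{b,b'})$ is zero or a weighted
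shift by $d$ steps, where
\begin{equation}\label{shift}
\wt b=s_i\wt b'-d\alpha_i,\qquad\text{and}\qquad
\sigma(\pi_i^q(c_{b,b'}))=\delta_{b,b'}\,z^{-\langle\wt b,\alpha_i^\vee\rangle}.
\end{equation}
The next lemma is in \cite{MY}, apart from the differentiability.

\begin{lemma}\label{limit}
The map $q\mapsto\pi_i^q(c_{b,b'})$ extends to a continuously differentiable map
$[0,1)\to\cT$. Its value at $0$ is $Z^{\varepsilon_i(b')}p^k(Z^*)^{\varphi_i(b)}$
if $b=\tilde f_i^kb'$ with $k\geq0$, where $p^0=1$, and is zero otherwise.
\end{lemma}

\begin{proof}
Both $\sa_q$ and $\sg_q$ are norm-holomorphic in $|q|<1$. Realize the
$(m+1)$-dimensional $U_q\mathfrak{sl}_2$-module inside $(\mathbb{C}^2)^{\otimes m}$,
with highest vector $v=v_+^{\otimes m}$. Then $F^{(l)}v$ equals
$v_-^{\otimes l}\otimes v_+^{\otimes(m-l)}$ plus other monomials multiplied by
positive powers of $q$. So the matrix coefficients in the basis $\{F^{(l)}v\}$
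are polynomials in $q$ and the four generators, and they have the stated values
at $q=0$.

In general, fix $q_0\in[0,1)$. Choose a basis of weight vectors of
$\ker E_i\subset V_\lambda$ that is rational in $q$ and remains a basis at $q_0$,
and apply the $F_i^{(l)}$. The resulting basis is related to $\{\zeta_b\}$ by a
matrix that is regular and invertible at $q_0$. For $q_0=0$ we take lifts of the
crystal elements killed by $\tilde e_i$, and this matrix is then the identity at
$0$.
\end{proof}

For any word $\bi=(i_1,\dots,i_n)$, reduced or not, let
$s_\bi=s_{i_1}\cdots s_{i_n}$ and $H_\bi=\ell^2(\ZZ_\geq^n)$, with vacuum vector
$\Omega=e_{(0,\dots,0)}$. For $0\leq q<1$ define $\pi_\bi^q:\cP\to\cT^{\otimes n}$ by
\begin{equation}\label{word}
\pi_\bi^q(x_b)=\sum_{b_1,\dots,b_{n-1}}\pi_{i_1}^q(c_{b,b_1})\otimes
\pi_{i_2}^q(c_{b_1,b_2})\otimes\dots\otimes\pi_{i_n}^q(c_{b_{n-1},b_\lambda}).
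\end{equation}
For the empty word this means $\delta_{b,b_\lambda}$. Define
$\Pi_\bi^q:\cP\to\cT^{\otimes n}\otimes C(T_S)$ by
$\Pi_\bi^q(x_b)=\pi_\bi^q(x_b)\otimes\chi_\lambda$, where $\chi_\lambda$ is the
character $\lambda$.

We give $e_m\in H_\bi$ the \emph{weight} $-\sum_km_k\beta_k$, where
$\beta_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$. By \eqref{shift}, if
$\deg x=(\mu,\lambda)$ then $\pi_\bi^q(x)$ adds $\mu-s_\bi\lambda$ to weights.
When $\bi$ is reduced the $\beta_k$ are positive roots. In that case the
\emph{level} of $e_m$ is the height of $\sum m_k\beta_k$, and $Q_l$ denotes the
finite rank projection onto level $l$.

We use the following results of Soibelman and Stokman--Dijkhuizen
\cite{So,KS,SD}; see also \cite[Sections 2 and 3]{NT}. Here $0<q<1$ and $\bi$ is
a reduced word for $w$.

\begin{itemize}
\item[(R1)] Up to equivalence, the representation $\pi_\bi^q$ of $C(G_q)$ depends
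only on $w$. It is irreducible on $C(Y_q)$ if $w\in W^S$. If $w$ is the longest
element $w_0$, then $\Pi_\bi^q$ is faithful on $C(Y_q)$.

\item[(R2)] $\pi_\bi^q(x_{w\lambda})=\bigotimes_k\sg_{q_{i_k}}^{m_k}$, where
$m_k=\langle s_{i_{k+1}}\cdots s_{i_n}\lambda,\alpha_{i_k}^\vee\rangle$. All $m_k$
are positive if $w\in W^S$ and $\lambda=\rho_S$.

\item[(R3)] $\pi_\bi^q(x_b)=0$ unless $\wt b$ is a weight of the Demazure module
generated by $\zeta_{b_{w\lambda}}$. In particular, it is zero unless
$\wt b-w\lambda$ is a sum of positive roots; and for $w,w'\in W^S$ we have
$\pi_\bi^q(x_{w'\rho_S})=0$ unless $w'\leq w$ in the Bruhat order.
\end{itemize}

By Lemma \ref{limit}, (R2) and (R3) also hold at $q=0$. The crystal limit
$C(Y_0)$ of \cite{MY} is the closure of $\Pi_\bi^0(\cP)$ for a reduced word $\bi$
of $w_0$. Since the inclusion $V_{\lambda+\mu}\subset V_\lambda\otimes V_\mu$
respects crystal bases, we have for every word, as in \cite{MY},
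\begin{equation}\label{mult}
\pi_\bi^0(x_bx_{b'})=
\begin{cases}
\pi_\bi^0(x_{b\otimes b'})&\text{if }b\otimes b'\in B(\lambda+\mu),\\
0&\text{otherwise.}
\end{cases}
\end{equation}

\begin{lemma}\label{cyclic}
If $\bi$ is a reduced word for $w\in W^S$, then $\Omega$ is cyclic for
$\pi_\bi^q(\cP)$ for all $0\leq q<1$.
\end{lemma}

\begin{proof}
By (R1) we may take $q=0$. We show by induction on the length that every basis
vector has the form $\pi_\bi^0(x_b)^*\Omega$. Write $\bi=(i,\bi')$ and
$w=s_iw'$. Then $w'\in W^S$ and $\langle w'\rho_S,\alpha_i^\vee\rangle>0$. Given
a basis vector $e_l\otimes e_m$, choose $b'$ with
$\pi_{\bi'}^0(x_{b'})^*\Omega=e_m$, and let $\mu$ be a large multiple of $\rho_S$.

By (R2), $\pi_{\bi'}^0(x_{w'\mu}x_{b'})^*\Omega=e_m$. So by \eqref{mult},
$b''=b_{w'\mu}\otimes b'$ lies in the highest component and
$\pi_{\bi'}^0(x_{b''})^*\Omega=e_m$. For large $\mu$ the tensor product rule gives
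\[
\varepsilon_i(b'')=\max\{0,\ \varepsilon_i(b')-\langle w'\mu,\alpha_i^\vee\rangle\}=0,
\qquad\varphi_i(b'')\geq l.
\]
Let $b$ be the element of the $i$-string of $b''$ with $\varphi_i(b)=l$. By Lemma
\ref{limit}, $\pi_i^0(c_{b,b_1})^*e_0$ is $e_l$ if $b_1=b''$ and is zero
otherwise. Hence $\pi_\bi^0(x_b)^*\Omega=e_l\otimes e_m$.
\end{proof}

The next three lemmas describe the effect of changing a reduced word, deleting
letters, and repeating a letter.

\begin{lemma}\label{change}
Let $\bi,\bi'$ be reduced words for $w\in W$. There are weight-preserving
unitaries $R_q:H_\bi\to H_{\bi'}$, $0\leq q<1$, with
$\pi_{\bi'}^q=\Ad R_q\circ\pi_\bi^q$. For each $q_*<1$ there is a constant $C$
such that
\[
\|(R_q-R_{q'})Q_l\|\leq Cl\,|q-q'|\qquad(l\geq0,\ \ q,q'\in[0,q_*]).
\]
\end{lemma}

\begin{proof}
It suffices to treat $S=\emptyset$; write $\rho=\rho_\emptyset$. For $q>0$ an
intertwiner exists by (R1), and by (R2) it can be normalized so that
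$R_q\Omega=\Omega$. Thus the two vacuum states on $\cP$ agree for $q>0$, and by
continuity for $q=0$. Lemma \ref{cyclic} then provides $R_0$. For all $q$ we
have $R_q\pi_\bi^q(x)\Omega=\pi_{\bi'}^q(x)\Omega$, so $R_q$ preserves weights.

For $b\in B(\rho)$ put $y_b(q)=\sum_{b'}(g(q)^{1/2})_{b,b'}\,\pi_\bi^q(x_{b'})$,
and define $y_b'(q)$ likewise from $\bi'$. These operators are Lipschitz in
$q\in[0,q_*]$, and unitarity of the corepresentation $V_\rho$ gives
$\sum y_b^*y_b=\sum y_b'^*y_b'=1$. By (R3), $y_b$ and $y'_b$ strictly lower the
level unless $b=b_{w\rho}$. By (R2), the two operators with $b=b_{w\rho}$
preserve levels and have norm at most $q_*$ on each positive level.

Let $X=R_q-R_{q'}$ and $d_l=\max_{k\leq l}\|XQ_k\|$, so that $d_0=0$. Since
$R_qy_b(q)=y'_b(q)R_q$, we have $\|y_b'(q)X-Xy_b(q)\|=O(|q-q'|)$. Hence for unit
vectors $\xi,\eta$ of level $l\geq1$,
\[
|\langle X\xi,\eta\rangle|\leq\sum_b|\langle Xy_b(q)\xi,y_b'(q)\eta\rangle|+C_1|q-q'|,
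\]
with $C_1$ independent of $l$. Let $s,t\leq q_*$ be the norms of $y_b(q)\xi$ and
$y_b'(q)\eta$ for $b=b_{w\rho}$. By the Cauchy--Schwarz inequality the sum is at
most
\[
d_l\,st+d_{l-1}\sqrt{(1-s^2)(1-t^2)}\leq d_l\,st+d_{l-1}(1-st)
\leq d_{l-1}+q_*^2(d_l-d_{l-1}).
\]
Therefore $d_l-d_{l-1}\leq C_1|q-q'|/(1-q_*^2)$, and the estimate follows.
\end{proof}

For $J\subset\{1,\dots,n\}$, let $\bi\setminus J$ be the word obtained by deleting
the positions in $J$, and let $\sigma_J$ apply $\sigma$ to the tensor factors in
$J$. The range of $\sigma_J$ acts on
$H_\bi^J=H_{\bi\setminus J}\otimes\ell^2(\ZZ^J)$. We define weights on this space
by the same formula $-\sum m_k\beta_k$ as for $H_\bi$.

\begin{lemma}\label{delete}
There are a homomorphism $\kappa:P\to\ZZ^J$ and a unitary multiplier $D$ of
$\cK(H_{\bi\setminus J})\otimes C(\TT^J)$, both independent of $q$, such that
\[
\sigma_J\pi_\bi^q(x)=D\big(\pi_{\bi\setminus J}^q(x)\otimes z^{\kappa(\lambda)}\big)D^*
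\qquad\text{when }\deg x=(\mu,\lambda).
\]
If $u$ preserves the weights of $H_{\bi\setminus J}$, then $D(u\otimes1)D^*$
preserves those of $H_\bi^J$.
\end{lemma}

\begin{proof}
Given $\lambda\in P$ and integers $d=(d_k)_{k\notin J}$, define recursively
$\mu_n=\lambda$ and $\mu_{k-1}=s_{i_k}\mu_k-d_k\alpha_{i_k}$. Here, for $k\in J$,
we put $d_k=-\langle\mu_k,\alpha_{i_k}^\vee\rangle$, so that $\mu_{k-1}=\mu_k$.
Then $(d_k)_{k\in J}=\kappa'(d)+\kappa(\lambda)$ for two homomorphisms $\kappa'$
and $\kappa$. Let $D(e_m\otimes z^l)=e_m\otimes z^{l+\kappa'(m)}$.

By \eqref{shift}, $\sigma_J$ kills the terms of \eqref{word} in which
$b_{k-1}\neq b_k$ for some $k\in J$ (with $b_0=b$, $b_n=b_\lambda$). Each remaining
term becomes a term of $\pi_{\bi\setminus J}^q(x_b)$, a weighted shift by some
$d$, multiplied by $z^{\kappa'(d)+\kappa(\lambda)}$. This proves the formula.

For $\lambda=0$ and $d=m$, the weight $\mu_0$ is that of
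$e_m\in H_{\bi\setminus J}$ and also that of $e_m\otimes z^{\kappa'(m)}\in H_\bi^J$.
So $D(e_m\otimes z^l)$ has weight $\wt e_m-\sum_{k\in J}l_k\beta_k$, which gives
the last assertion.
\end{proof}

\begin{lemma}\label{repeat}
Suppose $i_j=i_{j+1}$, and let $J=\{j+1\}$. There is a norm-continuous family of
weight-preserving unitaries $V_q:H_\bi^J\to H_\bi$, $0\leq q<1$, with
$\pi_\bi^q=\Ad V_q\circ\sigma_J\pi_\bi^q$.
\end{lemma}

\begin{proof}
We act only on the factors $j$ and $j+1$, and write $q$ for $q_{i_j}$ and
$\sa,\sg$ for $\sa_q,\sg_q$. We have to intertwine the pair
$(\sa\otimes z^{-1},\sg\otimes z^{-1})$ with the pair
\[
\hat\sa=\sa\otimes\sa-q\,\sg\otimes\sg,\qquad
\hat\sg=\sg\otimes\sa+\sa^*\otimes\sg.
\]
Since $\beta_{j+1}=-\beta_j$, weights are preserved if $m_{j+1}-m_j$ is. For all
$0\leq q<1$, the operator $\hat\sg$ is normal and
\[
\hat\sa^*\hat\sa+\hat\sg^*\hat\sg=1=\hat\sa\hat\sa^*+q^2\hat\sg^*\hat\sg,\qquad
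\hat\sa\hat\sg=q\hat\sg\hat\sa,\qquad\hat\sa\hat\sg^*=q\hat\sg^*\hat\sa.
\]

For $k\in\ZZ$, list the vectors $e_m\otimes e_{m+k}$ in increasing order as
$f_0,f_1,\dots$, and let $H^{(k)}$ be their closed span. Then
$\hat\sa f_r=\omega_{r-1}f_{r-1}-t_rf_r$, where
\[
t_r=q^{2r+|k|+1},\qquad\omega_r=\big((1-q^{2r+2})(1-q^{2r+2|k|+2})\big)^{1/2},
\qquad\omega_{-1}=0.
\]
So the kernel of $\hat\sa$ in $H^{(k)}$ is spanned by
$\eta_k=\sum_r(\prod_{l<r}t_l/\omega_l)f_r$. Put $\xi_k=\eta_k/\|\eta_k\|$. The
operator $\hat\sg$ is unitary on $\ker\hat\sa$, maps $H^{(k)}$ to $H^{(k-1)}$ and
has nonnegative entries. Hence $\hat\sg\xi_k=\xi_{k-1}$. By the relations,
\[
V_q(e_m\otimes z^{m+k})=\prod_{l=1}^m(1-q^{2l})^{-1/2}\,(\hat\sa^*)^m\xi_k
\]
defines an isometry which intertwines the two pairs and their adjoints.

On the orthogonal complement of its range, $\hat\sa$ is injective and
$\hat\sa\hat\sa^*\geq1-q^2$, so $\hat\sa$ is invertible. There
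$\hat\sa\hat\sg\hat\sa^{-1}=q\hat\sg$ forces the normal operator $\hat\sg$ to vanish,
and so $\hat\sa$ is unitary. But the powers of the contraction $\hat\sa$ tend
strongly to zero, because it acts on the span of $f_0,\dots,f_r$ with eigenvalues
$-t_0,\dots,-t_r$. Thus $V_q$ is unitary.

To prove continuity, define $\tilde V_q$ in the same way with $\eta_k$ in place of
$\xi_k$. For $r\leq l\leq r+m$ we have
\[
\langle(\hat\sa^*)^mf_r,f_l\rangle
=(-1)^d\,\omega_r\cdots\omega_{l-1}\,h_d(t_r,\dots,t_l),\qquad d=m+r-l,
\]
where $h_d$ is the complete homogeneous symmetric polynomial; the other entries
vanish. Hence the entries of $\tilde V_q$ extend holomorphically to $|q|<1$. For
$|q|\leq c<1$, the products of consecutive $\omega$'s and their inverses are
uniformly bounded, the coefficient of $f_r$ in $\eta_k$ is $O(c^{r^2})$, and
\[
|h_d(t_r,\dots,t_l)|\leq h_d(c,c^3,c^5,\dots)=c^d\prod_{s=1}^d(1-c^{2s})^{-1}=O(c^d).
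\]
So the $(l,m)$ entry of the $k$-th block of $\tilde V_q$ is
\[
O\Big(\sum_{r\geq\max(0,l-m)}c^{r^2+m+r-l}\Big)=O(c^{|l-m|}),
\]
uniformly in $k$. Thus $\tilde V_q$ is locally bounded with holomorphic entries,
and therefore norm-continuous. For $0\leq q<1$ we have
$\tilde V_q^*\tilde V_q\geq1$ and $V_q=\tilde V_q(\tilde V_q^*\tilde V_q)^{-1/2}$.
\end{proof}

\section{Approximately inner homotopies}

In this section $q$ ranges over a fixed interval $[0,q_*]$ with $q_*<1$, and $A$
is a separable unital C*-algebra. Let $T$ act on a unital C*-algebra $\cD$. On
$\mathcal{B}(H_\bi)$, on $\cT^{\otimes n}$ and on its quotients we use the action
defined by the weights.

An \emph{admissible path} in $\cD$ is a norm-continuous family of $T$-fixed
unitaries $u_q$ with $u_0=1$. A \emph{homotopy} is a point-norm continuous family
of unital homomorphisms $\phi_q:A\to\cD$. We say that $u$ \emph{implements} $\phi$
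within $\epsilon$ on $F\subset A$ if
\[
\|u_q\phi_0(a)u_q^*-\phi_q(a)\|<\epsilon\qquad\text{for all }q\text{ and all }a\in F.
\]
The homotopy is \emph{approximately inner} if such an admissible path exists for
every $\epsilon>0$ and every finite, equivalently every compact, set $F$.

If the action is continuous and $\cI$ is an invariant ideal, then
$(\cD/\cI)^T=\cD^T/\cI^T$. So admissible paths in $\cD/\cI$ lift to $\cD$.

\begin{lemma}\label{cut}
Let $\cI$ be separable with a continuous action of $T$, and let $v$ be an
admissible path in $M(\cI)$. Let $F\subset M(\cI)$ be finite, and suppose that
$\dist(v_qav_q^*-a,\cI)<\epsilon$ for all $q$ and $a\in F$. Then there are
admissible paths $v^{(k)}$ in $1+\cI$ such that $v_q^{(k)}\to v_q$ strictly,
uniformly in $q$, and
\[
\|v_q^{(k)}av_q^{(k)*}-v_qav_q^*\|<2\epsilon\qquad\text{for all }k,\ q\text{ and }a\in F.
\]
\end{lemma}

\begin{proof}
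Let $B$ be the separable unital C*-algebra generated by $\cI$, $F$ and the $v_q$.
Taking convex combinations in an invariant approximate unit, we obtain an
approximate unit $(h_k)\subset\cI^T$ of $\cI$ which is quasicentral for $B$
\cite{Ar}. Its class $h$ in $B_\infty=\ell^\infty(B)/c_0(B)$ commutes with $B$. So
$f\otimes b\mapsto f(h)b$ defines a homomorphism $\Psi:C([0,1],B)\to B_\infty$.
Since $(1-h)\cI=0$, it kills the $\cI$-valued functions vanishing at $1$. Hence
\[
\|\Psi(f)\|\leq\sup_r\dist(f(r),\cI)\qquad\text{whenever }f(1)=0.
\]

Put $\hat v_q=\Psi(r\mapsto v_{rq})$. This is a norm-continuous path of unitaries
with $\hat v_0=1$. We have $\hat v_qx=v_qx$ and $x\hat v_q=xv_q$ for $x\in\cI$,
and the inequality above gives $\|\hat v_qa\hat v_q^*-v_qav_q^*\|<2\epsilon$ for
$a\in F$. As $v_0=1$, the element $\hat v_q-1$ lies in the image of
$\ell^\infty(\cI^T)$. Lift $\hat v$ to a norm-continuous path of unitaries in
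$1+\ell^\infty(\cI^T)$ starting at $1$. Its components $v^{(k)}$ are equicontinuous
in $q$, so they have the required properties once finitely many are discarded.
\end{proof}

\begin{lemma}\label{extend}
Let $\cD$ be separable with a continuous action of $T$, and let $\cI$ be an
invariant ideal. A homotopy $\phi_q:A\to\cD$ is approximately inner if its images
in $\cD/\cI$ and in $M(\cI)$ are.
\end{lemma}

\begin{proof}
Fix $F$ and $\epsilon$. Choose an admissible path $u$ in $\cD$ which implements
$\phi$ within $\epsilon$ modulo $\cI$, and an admissible path $u'$ in $M(\cI)$
which implements it within $\epsilon$ there. Then $v=u^*u'$ satisfies the
hypothesis of Lemma \ref{cut} for the image of $\phi_0(F)$, with $2\epsilon$ in
place of $\epsilon$. The path $uv^{(1)}$ in $\cD$ implements $\phi$ within
$5\epsilon$ in $M(\cI)$ and within $\epsilon$ in $\cD/\cI$. Since
$\cD\to M(\cI)\oplus\cD/\cI$ is isometric, we are done.
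\end{proof}

\begin{lemma}\label{lift}
Let $\bi$ be reduced of length $n\geq1$, and let $\psi:A\to\cT^{\otimes n}$ be a
unital homomorphism. Let $\phi_q:A\to\cT^{\otimes n}/\cK$ be an approximately inner
homotopy such that $\psi$ lifts $\phi_0$. Then there is a strongly continuous
family of weight-preserving unitaries $U_q$ on $H_\bi$, with $U_0=1$, such that
$\Ad U_q\circ\psi$ is an approximately inner homotopy into $\cT^{\otimes n}$ which
lifts $\phi_q$.
\end{lemma}

\begin{proof}
Let $F_k\subset A$ be increasing finite sets with dense union. Choose admissible
paths $\tilde u^{(k)}$ in $\cT^{\otimes n}$ which implement $\phi$ within $2^{-k}$
on $F_k$ modulo $\cK$. We construct admissible paths $u^{(k)}$ congruent to
$\tilde u^{(k)}$ modulo $\cK$, starting from $u^{(1)}=\tilde u^{(1)}$.

Given $u^{(k)}$, apply Lemma \ref{cut} to $v=u^{(k)*}\tilde u^{(k+1)}$ and
$\psi(F_k)$, with $\epsilon=2^{1-k}$. Let $\tilde v$ be a sufficiently late term
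of the resulting sequence, and put $u^{(k+1)}=u^{(k)}\tilde v^*v$. Then for all
$q$, all $a\in\psi(F_k)$ and all $l\leq k$,
\[
\|u_q^{(k+1)}au_q^{(k+1)*}-u_q^{(k)}au_q^{(k)*}\|<2^{2-k},\qquad
\|(u_q^{(k+1)}-u_q^{(k)})Q_l\|<2^{-k}.
\]
By the second estimate, $u_q^{(k)}$ converges on each finite-dimensional level,
uniformly in $q$, to a unitary $U_q$. By the first,
$u_q^{(k)}\psi(a)u_q^{(k)*}$ converges in norm, uniformly in $q$, for every
$a\in A$. The limit is $U_q\psi(a)U_q^*$, and its class modulo $\cK$ is
$\phi_q(a)$.
\end{proof}

We do not know that the unitaries $R_q$ of Lemma \ref{change} are
norm-continuous. The linear bound on their Lipschitz constants is enough,
because the harmonic series diverges.

\begin{lemma}\label{transfer}
Let $\bi,\bi',R_q$ be as in Lemma \ref{change}. Let $\phi_q$ and
$\phi_q'=\Ad R_q\circ\phi_q$ be homotopies from $A$ into $\cT^{\otimes n}$. Assume
that $A$ is densely spanned by elements $a$ for which $\phi_q'(a)$ shifts all
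weights by a fixed amount, independent of $q$. If $\phi$ is approximately inner in
$\mathcal{B}(H_\bi)$ and $\phi'$ is approximately inner in $\cT^{\otimes n}/\cK$,
then $\phi'$ is approximately inner in $\mathcal{B}(H_{\bi'})$.
\end{lemma}

\begin{proof}
Fix $\epsilon>0$ and a finite set $F$ of such elements, of norm at most one.
Choose admissible paths $u$ and $u'$ which implement $\phi$, and $\phi'$ modulo
$\cK$, within $\epsilon$ on $F$. After a small perturbation both are Lipschitz. Put
\[
v_q=u_q'^*R_qu_qR_0^*,\qquad a_q=u_q'^*\phi_q'(a)u_q'\quad(a\in F).
\]
Then $v_0=1$, each $v_q$ preserves weights, and
\[
\|(v_q-v_{q'})Q_l\|\leq C(l+1)|q-q'|,\qquad\|v_qa_0v_q^*-a_q\|<\epsilon.
\]
Also $\dist(a_q-a_0,\cK)<\epsilon$. By compactness of the interval there is $l_0$
such that $\|(a_q-a_0)Q_l\|<\epsilon$ for all $l>l_0$, all $q$ and all $a\in F$.

Given $\delta>0$, choose a finitely supported $f:\ZZ_\geq\to[0,1]$, equal to $1$
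for $l\leq l_0$, with $|f(l+1)-f(l)|\leq\delta/(l+1)$. Then
$\tilde v_q=\sum_lv_{qf(l)}Q_l$ is an admissible path. Let $a\in F$, and suppose
that $a_q$ shifts levels by $d$. Fix $l$ with $l+d\geq0$, and put $r=qf(l)$. We have
\[
\|(\tilde v_qa_0\tilde v_q^*-v_ra_0v_r^*)Q_l\|
\leq C(l+d+1)|f(l+d)-f(l)|\leq C|d|(|d|+1)\delta,
\]
which is less than $\epsilon$ for small $\delta$. Next,
$\|v_ra_0v_r^*-a_r\|<\epsilon$. Finally $\|(a_r-a_q)Q_l\|<2\epsilon$, because $r=q$
when $l\leq l_0$. The operator $\tilde v_qa_0\tilde v_q^*-a_q$ shifts levels by
$d$, so its norm is the supremum of its norms on the levels, and is at most
$4\epsilon$. Hence $u'\tilde v$ implements $\phi'$ within $5\epsilon$ on $F$.
\end{proof}

\section{The groupoid realization of quantum homogeneous spaces}

Fix a reduced word for each $w\in W^S$, and write $\pi_w^q,\Pi_w^q,H_w$
accordingly. For $0\leq q<1$, let $A_q^n$ be the closure of the image of $\cP$
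under $\bigoplus\Pi_w^q$ in
\[
\mathcal{E}^n=\bigoplus_{w\in W^S,\ \ell(w)\leq n}\cT^{\otimes\ell(w)}\otimes C(T_S).
\]
We let $T\times T$ act on $\mathcal{E}^n$ as follows: if $y$ adds $\nu$ to the
weights of $H_w$, then $y\otimes\chi_\lambda$ has degree $(\nu+w\lambda,\lambda)$.
The map $\cP\to A_q^n$ then preserves degrees.

A word $\bj$ is of one of the following three kinds.

\begin{itemize}
\item[(i)] It is a reduced word for some $w\in W^S$.

\item[(ii)] It is a reduced word for some $w\notin W^S$. Then $w$ has a reduced
word $(\bk,i)$ with $\alpha_i\in S$. Since $\pi_i^q(x_b)=\delta_{b,b_\lambda}1$ for
$\lambda\in P_+^S$, we have $\pi_{(\bk,i)}^q=\pi_\bk^q\otimes1$ on $\cP$.

\item[(iii)] It is not reduced. Write $\bj=(\bk,i,\bl)$ with $\bl$ reduced and
$(i,\bl)$ not reduced. Then $s_\bl$ has a reduced word $\bl'$ beginning with $i$.
Put $\bj'=(\bk,i,\bl')$ and $\bj''=(\bk,\bl')$. By \eqref{word},
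\begin{equation}\label{split}
\pi_\bj^q(x_b)=\sum_{b'}\pi_{(\bk,i)}^q(c_{b,b'})\otimes\pi_\bl^q(x_{b'}),
\end{equation}
and likewise for $\bj'$. So $1\otimes R_q$ intertwines $\pi_{\bj'}^q$ with
$\pi_\bj^q$. By Lemmas \ref{delete} and \ref{repeat}, when $\deg x=(\mu,\lambda)$,
\begin{equation}\label{shorten}
\pi_{\bj'}^q(x)=V_qD\big(\pi_{\bj''}^q(x)\otimes z^{\kappa(\lambda)}\big)D^*V_q^*.
\end{equation}
\end{itemize}

For $q>0$ the exact sequence below is that of \cite[Theorem 3.1]{NT}. We need it
at $q=0$ as well.

\begin{lemma}\label{exact}
Let $0\leq q<1$. If $|\bj|\leq n$, then $\Pi_\bj^q$ factors through $A_q^n$, and
$A_q^n\simeq C(Y_q)$ for $n\geq\ell(w_0)$. If $|\bj|=n\geq1$, then $\pi_\bj^q$
induces a homomorphism $\tau_\bj^q:A_q^{n-1}\to\cT^{\otimes n}/\cK$. The sequence
\[
0\to\mathcal{J}^n\to A_q^n\to A_q^{n-1}\to0,\qquad
\mathcal{J}^n=\bigoplus_{w\in W^S,\ \ell(w)=n}\cK(H_w)\otimes C(T_S),
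\]
is exact.
\end{lemma}

\begin{proof}
The first assertion follows by induction on $|\bj|$ from Lemma \ref{change} and
(i)--(iii). In case (iii) we use that
$\chi_\lambda\mapsto z^{\kappa(\lambda)}\otimes\chi_\lambda$ is a homomorphism on
$C(T_S)$. Each $w$ has a reduced word which is a subword of a given reduced word
$\bi$ for $w_0$. So by Lemmas \ref{change} and \ref{delete}, each $\Pi_w^q$ factors
through $\Pi_\bi^q$. This identifies $A_q^n$ with $C(Y_q)$ for $n\geq\ell(w_0)$.

Let $|\bj|=n$. By Lemma \ref{delete}, each
$(\sigma_{\{k\}}\otimes\mathrm{id})\Pi_\bj^q$ factors through $A_q^{n-1}$. Since
$\bigcap_k\ker\sigma_{\{k\}}=\cK$, the map $\Pi_\bj^q$ factors through $A_q^{n-1}$
modulo $\cK\otimes C(T_S)$. Evaluation at $1\in T_S$ gives $\tau_\bj^q$. It also
follows that the kernel of $A_q^n\to A_q^{n-1}$ lies in $\mathcal{J}^n$.

Conversely, let $w\in W^S$ have length $n$, and let $y$ be the image of
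$x_{w\rho_S}$ in $A_q^n$. By (R3) only its $w$-component is nonzero. By (R2),
$(y^*y)^k$ converges in norm to $p_\Omega\otimes1$, where $p_\Omega$ is the vacuum
projection on $H_w$. Multiplying by $x_{w\lambda}$ gives
$p_\Omega\otimes\chi_\lambda\in A_q^n$ for $\lambda\in P_+^S$, so
$p_\Omega\otimes C(T_S)\subset A_q^n$. By Lemma \ref{cyclic}, the ideal which this
generates is $\cK(H_w)\otimes C(T_S)$.
\end{proof}

By a \emph{section} over $[0,q_*]$ we mean a norm-continuous map
$q\mapsto a_q\in A_q^n\subset\mathcal{E}^n$. A partition of unity shows that every
section is a uniform limit of sums $\sum f_j(q)y_j$, with $f_j$ continuous and
$y_j\in\cP$. Hence $\Pi_\bj^q(a_q)$ is norm-continuous in $q$ when $|\bj|\leq n$,
and so is $\tau_\bj^q(a_q)$ when $|\bj|=n+1$.

We now recall the crystal groupoid of Sims and Yuncken \cite{SY}. Let
\[
X_S=\varprojlim_{\lambda\in P_+^S}B(\lambda),
\]
where $B(\mu+\lambda)\subset B(\mu)\otimes B(\lambda)$ is mapped to its right-hand
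factor. The equations $\xi_{\mu+\lambda}=(\Sigma^\lambda\xi)_\mu\otimes\xi_\lambda$
define commuting local homeomorphisms $\Sigma^\lambda$ of $X_S$. Put
\[
\fG_S=\{(\xi,\lambda-\mu,\eta)\mid\xi,\eta\in X_S,\ \lambda,\mu\in P_+^S,\
\Sigma^\lambda\xi=\Sigma^\mu\eta\},
\]
with product $(\xi,\nu,\eta)(\eta,\nu',\eta')=(\xi,\nu+\nu',\eta')$. This is an
amenable \'etale groupoid. Its topology has a basis of compact open sets
\[
O(a,b)=\{(\xi,\lambda-\mu,\eta)\mid\xi_\lambda=a,\ \eta_\mu=b,\
\Sigma^\lambda\xi=\Sigma^\mu\eta\},\qquad a\in B(\lambda),\ b\in B(\mu).
\]
By \cite[Theorem 9.4]{MY} and \cite[Sections 3 and 5]{SY}, the assignment
$x_a^*x_b\mapsto1_{O(a,b)}$ is an isomorphism $C(Y_0)\simeq C^*(\fG_S)$. It carries
our grading to the grading given by the continuous cocycle
\[
\deg(\xi,\lambda-\mu,\eta)=(\wt\eta_\mu-\wt\xi_\lambda,\ \mu-\lambda)\in P\times P.
\]

\begin{theorem}\label{main}
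$C(Y_q)\simeq C^*(\fG_S)$ for every $G$, every $S$ and every $0<q<1$. In particular
$C(G_q)\simeq C^*(\fG_\emptyset)$.

More precisely, there are $T\times T$-equivariant isomorphisms
$\theta_q:C(Y_0)\to C(Y_q)$, $0\leq q<1$, with $\theta_0=\mathrm{id}$, such that for
each $a\in C(Y_0)$ and $w\in W^S$ the map
\[
q\mapsto\Pi_w^q(\theta_q(a))=(U_{w,q}\otimes1)\,\Pi_w^0(a)\,(U_{w,q}\otimes1)^*
\]
is norm-continuous. Here $U_{w,q}$ is a strongly continuous family of
weight-preserving unitaries on $H_w$.
\end{theorem}

\begin{proof}
We first work on an interval $[0,q_*]$. We prove by induction on $n$ that there are
strongly continuous families of weight-preserving unitaries $U_{w,q}$, for
$w\in W^S$ with $\ell(w)\leq n$, which satisfy $U_{w,0}=1$ and the following two
conditions.

\begin{itemize}
\item[(a)] $\theta_q^n=\Ad\bigoplus_w(U_{w,q}\otimes1)$ maps $A_0^n$ onto $A_q^n$,
and $q\mapsto\theta_q^n(a)$ is a section for each $a\in A_0^n$.

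\item[(b)] Every word $\bj$ with $|\bj|\leq n$ is \emph{good}, meaning that the
homotopy $\pi_\bj^q\theta_q^n$ is approximately inner in $\mathcal{B}(H_\bj)$.
\end{itemize}

Note that $\theta_q^n$ automatically preserves degrees, and that approximate
innerness can be tested on homogeneous elements. For $n=0$ we have $A_q^0=C(T_S)$,
and we take the identity. Assume (a) and (b) for $n-1$.

\emph{Step 1: if $|\bj|=n$, then $\tau_\bj^q\theta_q^{n-1}$ is approximately inner
in $\cT^{\otimes n}/\cK$.} Put $\cI_k=\bigcap_{|J|=k+1}\ker\sigma_J$ for $k<n$, and
$\cI_n=\cT^{\otimes n}$. Then $\cI_0=\cK$, and the maps $\sigma_J$ give
\[
\cI_k/\cI_{k-1}\simeq\bigoplus_{|J|=k}\cK(H_{\bj\setminus J})\otimes C(\TT^J),
\qquad1\leq k\leq n.
\]
Let $a\in A_0^{n-1}$ have degree $(\mu,\lambda)$. By Lemma \ref{delete}, the image of
$\tau_\bj^q\theta_q^{n-1}(a)$ in the multiplier algebra of the $J$-th summand is
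\[
D\big(\pi_{\bj\setminus J}^q\theta_q^{n-1}(a)\otimes z^{\kappa(\lambda)}\big)D^*.
\]
The word $\bj\setminus J$ is good. If $u$ is an admissible path for it, then
$D(u\otimes1)D^*$ is an admissible path of multipliers, with the same error. So our
homotopy is approximately inner in $M(\cI_k/\cI_{k-1})$ for each $k$. Applying
Lemma \ref{extend} to $\cT^{\otimes n}/\cI_{k-1}$ for $k=n,n-1,\dots,1$ proves the
claim.

\emph{Step 2: condition (a).} For each $w\in W^S$ of length $n$, apply Lemma
\ref{lift} with $A=A_0^n$ and $\psi=\pi_w^0$, taking for $\phi_q$ the quotient map
onto $A_0^{n-1}$ followed by $\tau_w^q\theta_q^{n-1}$. This defines $U_{w,q}$ and
hence $\theta_q^n$. The map $q\mapsto\theta_q^n(a)\in\mathcal{E}^n$ is
norm-continuous for homogeneous $a\in A_0^n$, and so for all $a$.

Let $a$ have degree $(\mu,\lambda)$ and image $\bar a$ in $A_0^{n-1}$. Lift
$\theta_q^{n-1}(\bar a)$ to an element $a'\in A_q^n$ of the same degree. For
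$\ell(w)=n$, the $w$-components of $a'$ and $\theta_q^n(a)$ are
\[
\pi_w^q(a')\otimes\chi_\lambda\qquad\text{and}\qquad
U_{w,q}\pi_w^0(a)U_{w,q}^*\otimes\chi_\lambda.
\]
In both, the first factor lifts $\tau_w^q\theta_q^{n-1}(\bar a)$. Hence
$\theta_q^n(a)-a'\in\mathcal{J}^n$, and $\theta_q^n(a)\in A_q^n$ by Lemma
\ref{exact}. We obtain a commuting diagram with exact rows
\[
\begin{array}{ccccccccc}
0&\to&\mathcal{J}^n&\to&A_0^n&\to&A_0^{n-1}&\to&0\\
&&\downarrow&&\downarrow{\scriptstyle\theta_q^n}&&\downarrow{\scriptstyle\theta_q^{n-1}}&&\\
0&\to&\mathcal{J}^n&\to&A_q^n&\to&A_q^{n-1}&\to&0
\end{array}
\]
whose outer vertical arrows are isomorphisms. This proves (a). Words of length less
than $n$ remain good.

\emph{Step 3: reduced words of length $n$ are good.} Let $\bj$ be a reduced word for
$w$. If $w\in W^S$, the word fixed for $w$ is good by Lemma \ref{lift}. If
$w\notin W^S$, the word $(\bk,i)$ in (ii) is good because $\bk$ is. In either case
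$w$ has a good reduced word. By Step 1 and Lemma \ref{transfer}, $\bj$ is good.

\emph{Step 4: the remaining words of length $n$ are good.} We use the notation of
(iii). The shorter word $\bj''$ is good. If $u$ is an admissible path for it, then
by \eqref{shorten} the admissible path $V_qD(u_q\otimes1)D^*V_0^*$ serves for
$\bj'$, with the same error. So $\bj'$ is good.

The words $\bl$ and $\bl'$ are good. Choose admissible paths $u^{(m)}$ and
$u'^{(m)}$ for them whose errors tend to zero on every compact subset of $A_0^n$,
and put
\[
L_q^{(m)}=u_q^{(m)}R_0\,u_q'^{(m)*}:H_{\bl'}\to H_\bl.
\]
These unitaries preserve weights and are norm-continuous in $q$, and
$L_0^{(m)}=R_0$. For any section $a_q$, the map $q\mapsto(\theta_q^n)^{-1}(a_q)$ is
continuous by (a), so its range is compact. It follows that
$\Ad L_q^{(m)}(\pi_{\bl'}^q(a_q))\to\pi_\bl^q(a_q)$ uniformly in $q$. Applying this to
the generators and using \eqref{split}, we get
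\[
\Ad(1\otimes L_q^{(m)})\big(\pi_{\bj'}^q(a_q)\big)\to\pi_\bj^q(a_q)
\qquad\text{uniformly in }q
\]
for $a_q=x_b$. The same then holds for all elements of $\cP$, and hence for all
sections, in particular for $a_q=\theta_q^n(a)$. So if $u$ implements
$\pi_{\bj'}^q\theta_q^n$ within $\epsilon$ on a finite set $F$, then for large $m$
the admissible path $(1\otimes L_q^{(m)})u_q(1\otimes R_0^*)$ implements
$\pi_\bj^q\theta_q^n$ within $2\epsilon$ on $F$. This completes the induction.

Taking $n=\ell(w_0)$ proves the theorem on $[0,q_*]$. Finally, let $r_k$ increase to
$1$, and let $U^{(k)}_{w,q}$ be the families obtained on $[0,r_k]$. Put
$U_{w,q}=U_{w,q}^{(1)}$ on $[0,r_1]$, and inductively
\[
U_{w,q}=U_{w,q}^{(k+1)}\big(U_{w,r_k}^{(k+1)}\big)^*U_{w,r_k}\qquad(r_k\leq q\leq r_{k+1}).
\]
These families have the required properties on $[0,1)$.
\end{proof}

By \cite[Proposition 1.1]{NT}, the closed Poisson--Lie subgroups of $G$ are the
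groups $K^{S,L}$, where $L$ is a subgroup of $P^S$. The group $K^{S,L}$ is generated
by the semisimple subgroup with simple roots $S$ and the annihilator $T_L\subset T$
of $L$. The algebra $C(G_q/K_q^{S,L})$ is the fixed point algebra of $C(Y_q)$ under
right translation by $T_L$.

\begin{corollary}
Let $\Gamma$ be a closed subgroup of $T\times T$, with annihilator
$\Gamma^\perp\subset P\times P$. Then $C(Y_q)^\Gamma\simeq C^*(\deg^{-1}(\Gamma^\perp))$
for all $0\leq q<1$. In particular, for every closed Poisson--Lie subgroup,
\[
C(G_q/K_q^{S,L})\simeq C^*(\{(\xi,\nu,\eta)\in\fG_S\mid\nu\in L\}).
\]
\end{corollary}

\begin{proof}
Averaging over $\Gamma$ restricts a function on $\fG_S$ to the open and closed
subgroupoid $\deg^{-1}(\Gamma^\perp)$. So the C*-algebra of this subgroupoid is
$C^*(\fG_S)^\Gamma$. Now apply Theorem \ref{main}.
\end{proof}

This covers the compact semisimple groups that are not simply connected (take
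$S=\emptyset$ and $T_L$ central), the flag manifolds, and the Stiefel manifolds
$SU(n)_q/SU(m)_q$.

For a bicharacter $\omega$ on $P\times P$, let $C(Y_q)_\omega$ be the Rieffel
deformation of $C(Y_q)$, in which homogeneous elements multiply by
$a\cdot b=\omega(\deg a,\deg b)\,ab$. The multiparameter quantum groups of \cite{LS}
are of this form, with $Y=G$ \cite{Wa}.

\begin{corollary}
$C(Y_q)_\omega$ is isomorphic to the twisted groupoid C*-algebra
$C^*(\fG_S,\omega\circ(\deg\times\deg))$. For fixed $\omega$ it is therefore
independent of $q\in[0,1)$.
\end{corollary}

\begin{proof}
The equivariant isomorphism $\theta_q$ induces an isomorphism of the deformations.
On $C_c(\fG_S)$ the deformed product is the twisted convolution. In both completions,
averaging over $T\times T$ is a faithful conditional expectation onto
$C^*(\deg^{-1}(0))$, so the two norms agree.
\end{proof}

We remark that the isomorphisms of Theorem \ref{main} cannot be made compatible for
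all $S$ at once. Let $G=SU(3)$, with fundamental weights $\varpi_1,\varpi_2$. Let
$A_{1,q},A_{2,q}\subset C(G_q)$ be the two copies of $C(S_q^5)$, generated by the
$x_b$ with $b$ in $B(\varpi_1)$ and $B(\varpi_2)$ respectively. The weights of
$B(m\varpi_i)$ have multiplicity one. So the $T\times T$-fixed part of $A_{i,0}$ is
densely spanned by the functions $1_{O(b,b)}$ on the unit space, and the two fixed
parts commute with each other. For $q>0$ and $\bi=(1,2,1)$, let
\[
y=\pi_\bi^q(x_{\varpi_1})=\sa_q\otimes1\otimes\sa_q-q\,\sg_q\otimes\sa_q\otimes\sg_q,
\qquad y'=\pi_\bi^q(x_{\varpi_2})=1\otimes\sa_q\otimes1.
\]
The vectors $e_{(1,0,1)}$ and $e_{(0,1,0)}$ are eigenvectors of $y'^*y'$ with
different eigenvalues, whereas
$\langle y^*y\,e_{(1,0,1)},e_{(0,1,0)}\rangle=-q(1-q^2)^{3/2}\neq0$. Thus $y^*y$ and
$y'^*y'$ do not commute, and no $T\times T$-equivariant isomorphism
$C(G_0)\to C(G_q)$ carries $A_{i,0}$ onto $A_{i,q}$ for both $i=1$ and $i=2$.

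\end{document}
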